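\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{std}[thm]{Standing Condition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[AC Projections and Corona Algebras]{Approximately Central Projections and the Classification of Corona Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two non-unital classifiable C*-algebras $A$ and $B$ have isomorphic corona algebras if and only if $A\cong pM_n(B)p$ for a projection $p\in M_n(\widetilde B)$ whose scalar part has rank one. In that case they are stably isomorphic, and they are isomorphic if one of them is stable. This settles a question of Sakai for the classifiable class, with no axioms beyond ZFC. We also show that a stable classifiable algebra is determined by its corona among all separable stable C*-algebras. The proof attaches to an arbitrary isomorphism of coronas a sequence of approximately central projections, built from a self-similar representation of a Kazhdan group, and recovers the Elliott invariant from their cutdowns. As an application, the stable corona of the irrational rotation algebra $A_\theta$, or of its Flip orbifold, determines $\theta$ up to the action of GL$(2,\mathbb Z)$.
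\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the problem of recovering a non-unital simple C*-algebra $A$ from its corona $Q(A)=M(A)/A$. Sakai asked whether two separable simple non-unital C*-algebras with isomorphic coronas must be isomorphic (see \cite{El} and \cite[Question 4.19]{FGVV}). The difficulty is that an isomorphism of coronas comes with no regularity. Under the Continuum Hypothesis many coronas have automorphisms with no Borel lift \cite{PW,CF}, and the general rigidity theorems \cite{MV,Vi} assume forcing axioms. Within ZFC, coronas have been told apart by their K-groups and ideals, beginning with Elliott's work on matroid algebras \cite{El}, and by tensorial absorption. The latter method, due to Farah \cite{Fa} and Farah and Szab\'o \cite{FS}, answers Sakai's question for stabilized strongly self-absorbing algebras. These invariants do not separate the stable coronas of two irrational rotation algebras.

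Our approach is suggested by the K-theory of approximately central (AC) projections. An AC projection $e$ acts on $K_0$ by the cutdown $[P]\mapsto[\chi(ePe)]$, where $\chi$ is the characteristic function of $[\frac12,\infty)$. Kishimoto \cite{Ki} used cutdowns to classify AC projections up to central equivalence, that is, equivalence by an AC partial isometry. Walters \cite{Wa} computed them for a Powers-Rieffel projection in the Flip orbifold. A cutdown takes projections to projections, so it respects order, and order is what the K-theory of a corona loses. Given any isomorphism of coronas, we construct a sequence of projections that is AC relative to a prescribed separable algebra. We prove that its consecutive terms are centrally equivalent up to a multiplicity, and then compute its cutdowns.

The results are Theorems \ref{invariant} to \ref{rotation} below. A C*-algebra is called \emph{classifiable} if it is simple, separable, nuclear, $\Z$-stable, and satisfies the UCT. Here $\Z$ is the Jiang-Su algebra.

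\begin{dfn}
A \emph{rank one cutdown} of a non-unital C*-algebra $B$ is an algebra $pM_n(B)p$, where $p\in M_n(\widetilde B)$ is a projection whose image in $M_n(\mathbb C)$ has rank one.
\end{dfn}

The multiplier algebra of $pM_n(B)p$ is $pM_n(M(B))p$. So a rank one cutdown of $B$ has the same corona as $B$, and at best the corona can determine $B$ up to this operation.

\begin{ntn}
We write $T(A)$ for the cone of densely defined lower semicontinuous traces of $A$, with the topology of pointwise convergence on the Pedersen ideal. The space of continuous linear real functions on $T(A)$ is $\Aff(A)$, and $\rho_A:K_0(A)\to\Aff(A)$ is the usual pairing. The \emph{scale} of $A$ is the function $\Sigma_A(\tau)=\|\tau\|\in[0,\infty]$.
\end{ntn}

\begin{std}\label{standing}
The C*-algebra $A$ is non-unital, simple, separable, exact and $\Z$-stable, and $T(A)\neq\{0\}$.
\end{std}

The first theorem needs neither nuclearity nor the UCT.

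\begin{thm}\label{invariant}
Let $A$ and $B$ satisfy the Standing Condition, and suppose that $Q(A)\cong Q(B)$. Then there are group isomorphisms $\kappa_j:K_j(A)\to K_j(B)$ for $j=0,1$, a linear homeomorphism $\gamma^*:T(B)\to T(A)$, and a class $\alpha\in K_0(B)$ such that, with $\gamma f=f\circ\gamma^*$,
\begin{equation}\label{data}
\rho_B\,\kappa_0=\gamma\,\rho_A,\qquad \gamma\Sigma_A=\Sigma_B+\rho_B(\alpha).
\end{equation}
\end{thm}

For classifiable algebras this gives a complete answer.

\begin{thm}\label{main}
Let $A$ and $B$ be non-unital classifiable C*-algebras. Then $Q(A)\cong Q(B)$ if and only if $A$ is isomorphic to a rank one cutdown of $B$. When $A$ and $B$ have nonzero traces, this holds if and only if there exist $\kappa_0,\kappa_1,\gamma^*,\alpha$ as in Theorem \ref{invariant}.

In particular, if $Q(A)\cong Q(B)$ then $A$ and $B$ are stably isomorphic, and they are isomorphic if either one is stable.
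\end{thm}

For stable coronas, only one of the two algebras needs to be classifiable. Let $\K$ denote the compact operators on $\ell^2$.

\begin{thm}\label{super}
Let $A$ be classifiable and let $B$ be any separable C*-algebra. Then
\[
Q(A\otimes\K)\cong Q(B\otimes\K)\quad\Longleftrightarrow\quad A\otimes\K\cong B\otimes\K.
\]
\end{thm}

We do not decide Sakai's question for stable simple algebras of which neither is classifiable.

\medskip
\noindent{\bf Application.} Let $A_\theta$ be an irrational rotation algebra, let $A_\theta^\Phi$ be its fixed point algebra under the Flip, and put $G_\theta=\mathbb Z+\mathbb Z\theta$. For each $t\in(0,\infty]$ there is, up to isomorphism, one non-unital hereditary subalgebra $A_{\theta,t}$ of $A_\theta\otimes\K$ on which the canonical trace has norm $t$ (see Theorem \ref{soft}). Define $A^\Phi_{\theta,t}$ in the same way. The value $t=\infty$ gives the stabilizations.

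\begin{thm}\label{rotation}
The following are equivalent.
\begin{enumerate}
\item $Q(A_{\theta,t})\cong Q(A_{\theta',t'})$.
\item $Q(A^\Phi_{\theta,t})\cong Q(A^\Phi_{\theta',t'})$.
\item There is $\lambda>0$ with $\lambda G_\theta=G_{\theta'}$ and $\lambda t\in t'+G_{\theta'}$.
\end{enumerate}
For $t=t'=\infty$, and for $t=t'=1$, condition (3) says that $\theta$ and $\theta'$ are in the same GL$(2,\mathbb Z)$-orbit.
\end{thm}

For example, the algebras $Q(A^\Phi_{\theta,1})$ are purely infinite and simple, with $K_0=\mathbb R/G_\theta$, $[1]=0$ and $K_1=\mathbb Z^4$. As abstract groups these do not depend on $\theta$, yet the algebras fall into continuum many isomorphism classes. Also, $A_{\theta,1}$ and $A_{\theta,2}$ have isomorphic coronas but are not isomorphic, since $2G_\theta\neq G_\theta$. So the rank one cutdowns in Theorem \ref{main} cannot be left out.

The use of property (T) in extension theory goes back to Wassermann \cite{Was}, and Manuilov and Thomsen \cite{MT} used multiplicities of isolated representations as invariants of extensions. The closest earlier work is \cite{FS}, where property (T) transfers approximately central sequences from $Q(A\otimes\K)$ to $M(A)$. Our main new tool is a lifting theorem (Theorem \ref{lifting}) for homomorphisms on which no regularity is assumed. It applies to non-stable coronas too.

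\medskip
\noindent{\bf Structure Of Paper.} Section 2 fixes notation and states the results we quote.

Section 3 constructs the AC projections. Section 4 proves the central equivalence and deduces the lifting theorem.

Section 5 computes the K-theory of the minimal ideal of a multiplier algebra.

Section 6 computes the cutdowns and proves Theorems \ref{invariant}, \ref{main} and \ref{rotation}. Section 7 proves Theorem \ref{super}.

Section 8 is an appendix in which the Kazhdan group is constructed.

\section{Background Material}

This section sets up the conventions and records the known theorems used later.

\subsection{Conventions}\label{conventions}
Homomorphisms of C*-algebras are *-homomorphisms, not necessarily unital, and ideals are closed. We put
\[
A^s=A\otimes\K,\qquad N_A=M(A)\otimes\K,\qquad q:N_A\to N_A/A^s=Q(A)\otimes\K.
\]
We regard $M_n(M(A))$ as a corner of $N_A$, and $N_A$ as a hereditary subalgebra of $M(A^s)$. For separable $A$, Kasparov's stabilization theorem identifies equivalence classes of projections in $M(A^s)$ with isomorphism classes of countably generated Hilbert $A$-modules. The corner cut out by a projection is the algebra $\mathcal L(\E)$ of adjointable operators on its module $\E$. Countable direct sums of projections are formed in $M(A^s)$.

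For homomorphisms $\sigma,\sigma'$ on a unital algebra, $\sigma\sim\sigma'$ means that $\sigma'=v\sigma(\cdot)v^*$ for a partial isometry $v$ with $v^*v=\sigma(1)$. The direct sum of $n$ copies of a map or operator $\sigma$ is written $n\cdot\sigma$. In a stable C*-algebra every partial isometry $v$ has the form $uv^*v$, with $u$ in the identity component of the unitary group of the unitization. Hence every equivalence in $Q(A)\otimes\K$ is implemented by the image of a unitary of $\widetilde{N_A}$.

\subsection{Asymptotic Lifts}\label{asymptotic}
Let $\mathfrak AN=C_b([1,\infty),N)/C_0([1,\infty),N)$. An \emph{asymptotic morphism} $\phi:D\to N$ is a family of maps $\phi_t$, $t\ge1$, such that each $t\mapsto\phi_t(d)$ is bounded and continuous and the resulting map $D\to\mathfrak AN$ is a homomorphism. The functor $\mathfrak A$ is exact and $C_0([1,\infty),N)$ is contractible. So there are maps
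\[
K_*(\mathfrak AN)\cong K_*(C_b([1,\infty),N))\to K_*(N)
\]
that commute with boundary maps, and these define $\phi_*$ on K-theory.

For a projection $P$ in a matrix algebra over $D$, let $\phi[P]$ be the projection obtained by applying $\chi$ to the self-adjoint part of $\phi_t(P)$ for large $t$. This operation is well defined and additive on equivalence classes.

An \emph{asymptotic lift} of a homomorphism $\sigma:D\to Q(B)\otimes\K$ is an asymptotic morphism $\phi:D\to N_B$ with $q\phi_t=\sigma$ for every $t$. Then $q(\phi[P])=\sigma(P)$. By Section \ref{conventions}, if $\sigma'\sim\sigma$ then a unitary conjugate of $\phi$ is an asymptotic lift of $\sigma'$.

\subsection{Soft Projections}
Let $A$ satisfy the Standing Condition. Then $T(A)$ has a base that is a metrizable Choquet simplex. Strict inequalities between functions on $T(A)$ refer to nonzero traces. Let $L(A)$ be the set of strictly positive lower semicontinuous linear functions $T(A)\to[0,\infty]$, and put $\Aff^{++}(A)=L(A)\cap\Aff(A)$.

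Each trace extends canonically to $M(A^s)$. The \emph{rank} of a projection $P\in M(A^s)$ is the function $\widehat P(\tau)=\tau(P)$. We call $P$ \emph{soft} if $P\notin A^s$. The unit of $M(A)$ is soft and has rank $\Sigma_A$.

\begin{thm}\label{soft}
Every $F\in L(A)$ is the rank of a soft projection $P_F$, and two soft projections with the same rank are equivalent.
\end{thm}

Indeed, $A$ has stable rank one \cite{RoZ,FLL}, so its countably generated Hilbert modules are classified by the Cuntz semigroup \cite{CEI}. Rank identifies the classes in this semigroup that do not come from projections of $A^s$ with $L(A)$ \cite{ERS}. The statement depends only on $A^s$, so it applies to unital algebras such as $\Z$ as well.

Let $L_0(A)$ be the set of ranks of soft projections in $N_A$. By Theorem \ref{soft}, these are the $F\in L(A)$ with $F+F'=n\Sigma_A$ for some $n$ and some $F'\in L(A)\cup\{0\}$. So $L_0(A)$ contains $\Sigma_A$ and $\Aff^{++}(A)$, and it is closed under sums and positive multiples. For $F\in L_0(A)$ we choose $P_F$ in some $M_n(M(A))$.

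\begin{thm}\label{minimal} (Lin \cite{Li}; Kaftal, Ng and Zhang \cite{KNZ}.)
There is a smallest ideal $I_A$ of $N_A$ that properly contains $A^s$. It contains every projection of $N_A$ with rank in $\Aff(A)$. The quotient $J_A=I_A/A^s$ is purely infinite and simple.
\end{thm}

\subsection{Absorption and Classification}
A C*-algebra is \emph{separably $\Z$-stable} if each of its separable subsets lies in a separable $\Z$-stable C*-subalgebra.

\begin{thm}\label{FS} (Farah and Szab\'o \cite{FS}.)
For a separable C*-algebra $A$ the following are equivalent: $A$ is $\Z$-stable; $M(A)$ is separably $\Z$-stable; $Q(A^s)$ is separably $\Z$-stable.
\end{thm}

We use the classification theorem in the unified form given by Gong and Lin \cite{GL}. For the unital case and its history, see \cite{CGSTW}.

\begin{thm}\label{classification}
Two non-unital classifiable C*-algebras with nonzero traces are isomorphic if and only if their invariants $(K_0,K_1,T,\rho,\Sigma)$ are isomorphic.
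\end{thm}

A non-unital classifiable algebra without nonzero traces is purely infinite and stable. Such algebras are classified by $K_0$ and $K_1$, by the theorem of Kirchberg and Phillips (see \cite{RoBook}), and their coronas are simple \cite{RoI}.

\subsection{A Self-Similar Kazhdan Group}
For $i\ge1$ let $H_i=(\mathbb C^8)^{\otimes i}$, so that $H_{i+1}=\mathbb C^8\otimes H_i$. Transposes and conjugates of operators refer to the standard bases. Define the homomorphism
\[
\delta:\prod_{i\ge1}B(H_i)\to M_8\Big(\prod_{i\ge1}B(H_i)\Big),\qquad \delta(x)_i=x_{i+1}.
\]
The next lemma is proved in Section 8.

\begin{lem}\label{group}
There is a finitely generated group $\Gamma$ of unitaries in $\prod_iB(H_i)$ that has property (T), acts irreducibly on each $H_i$, and generates a C*-algebra $R$ with $\delta(R)=M_8(R)$.
\end{lem}

Fix a finite generating set $\Omega\subset\Gamma$ containing $1$. Fix also $\varepsilon\in(0,1)$ such that, in every unitary representation $u$ of $\Gamma$,
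\begin{equation}\label{gap}
\sum_{g\in\Omega}\|u(g)\xi-\xi\|^2\ \ge\ \varepsilon\|\xi\|^2
\end{equation}
for all $\xi$ orthogonal to the fixed vectors.

\section{The AC Kazhdan Projection}

Here we attach a sequence of AC projections to a homomorphism from $R$ into the corona of an exact C*-algebra. We begin with an estimate showing that the ideal does not interfere. Estimates of this kind are familiar from the theory of exact operator spaces \cite{Pi}.

\begin{lem}\label{exact}
There is $\eta\in(0,\varepsilon)$ such that, for every exact C*-algebra $B$ and all contractions $b_g\in B$,
\[
\limsup_{i\to\infty}\Big\|\sum_{g\in\Omega}b_g\otimes\overline{g_i}\Big\|\ \le\ |\Omega|-\eta.
\]
\end{lem}

\begin{proof}
Define $\eta$ by $10|\Omega|\sqrt\eta=\varepsilon/2$. A faithful representation of $B$ factors approximately through matrix algebras by completely positive contractions, and the resulting error in the norm above is uniform in $i$. So we may assume $B=M_k(\mathbb C)$.

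Identify $\mathbb C^k\otimes H_i$ with the Hilbert-Schmidt operators $H_i\to\mathbb C^k$. If the norm exceeds $|\Omega|-\eta$ for some $i$, there are unit vectors $T,T'$ with $\operatorname{Re}\langle b_gTg_i^*,T'\rangle>1-\eta$ for each $g\in\Omega$. Then
\[
\|b_gTg_i^*-T'\|_2\le\sqrt{2\eta},\qquad \|T^*T-T^*b_g^*b_gT\|_1\le2\eta,
\]
and hence $\|g_iT^*Tg_i^*-T'^*T'\|_1\le5\sqrt\eta$. Since $1\in\Omega$, the Powers-St\o rmer inequality gives
\[
\big\|\,g_i|T|g_i^*-|T|\,\big\|_2^2\ \le\ \|g_iT^*Tg_i^*-T^*T\|_1\ \le\ 10\sqrt\eta.
\]
The vectors of $B(H_i)$ fixed under conjugation are the scalars. As $|T|$ has rank at most $k$, its scalar component has squared norm at most $k8^{-i}$. By \eqref{gap}, $\varepsilon(1-k8^{-i})\le\varepsilon/2$, which is false for large $i$.
\end{proof}

Write $|x|^2=x^*x$ and consider
\[
\Delta_i^0=\sum_{g\in\Omega}|g\otimes1-1\otimes g_i^T|^2\ \in\ R\otimes B(H_i).
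\]
Its kernel in $H_j\otimes H_i$ consists of the $\Gamma$-intertwiners $H_i\to H_j$. So the kernel is one-dimensional for $j=i$ and zero otherwise. By \eqref{gap} the spectrum of $\Delta_i^0$ misses $(0,\varepsilon)$. The rank one projection $\omega_i$ onto the kernel therefore belongs to $R\otimes B(H_i)$. Taking a partial trace of $\omega_1$, we see that $R$ contains the projection $z=(1,0,0,\dots)$.

Now let $\mathcal L$ be a unital C*-algebra with a unital homomorphism $R\to\mathcal L$, which we omit from the notation. Let $B$ be exact and let $\Theta:\mathcal L\to Q(B)$ be any homomorphism. For each $y\in\mathcal L$ choose a lift $\tilde y\in M(B)$ of $\Theta(y)$ with $\|\tilde y\|\le\|y\|$. Put
\[
\Delta_i=\sum_{g\in\Omega}|\tilde g\otimes1-1\otimes g_i^T|^2\ \in\ M(B)\otimes B(H_i).
\]
The sequence $(\Delta_i)$ defines an element $\Delta$ of
\[
\mathcal P=\prod_iM(B)\otimes B(H_i)\ \Big/\ \bigoplus_iM(B)\otimes B(H_i).
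\]

Represent $\mathcal P$ faithfully and unitally on a Hilbert space $\mathcal H$. Then $M(B)$ acts on $\mathcal H$ by constant sequences, and $R$ has a commuting right action $\xi x=(1\otimes x_i^T)_i\,\xi$. On the orthogonal complement of $\overline{B\mathcal H}$ the left action factors through $Q(B)$. Split this complement into the range $\X$ and the kernel $\X'$ of the projection $\Theta(1)$. Through $\Theta$, the space $\X$ is a unital $\mathcal L$-$R$ bimodule.

\begin{lem}\label{projection}
Let $\epsilon_0=\eta^2/(2|\Omega|)$. For large $i$ the number $\epsilon_0$ is not in the spectrum of $\Delta_i$. The spectral projections $e_i$ of $\Delta_i$ for $[0,\epsilon_0]$ have the following properties.
\begin{enumerate}
\item[(a)] The range of $e=(e_i)\in\mathcal P$ is $\{\xi\in\X: x\xi=\xi x\text{ for all }x\in R\}$.
\item[(b)] $q(e_i)=(\Theta\otimes\id)(\omega_i)$.
\item[(c)] If $y\in\mathcal L\cap R'$, then $q(e_i)$ commutes with $\Theta(y)\otimes1$ and $\|[e_i,\tilde y\otimes1]\|\to0$. The cutdowns
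\[
\lambda_i(y)=e_i(\tilde y\otimes1)e_i
\]
define a homomorphism $(\lambda_i):\mathcal L\cap R'\to\mathcal P$.
\end{enumerate}
\end{lem}

\begin{proof}
The decomposition $\mathcal H=\overline{B\mathcal H}\oplus\X\oplus\X'$ reduces $\Delta$, and
\[
\langle\Delta\xi,\xi\rangle=\sum_{g\in\Omega}\|\tilde g\xi g^*-\xi\|^2 .
\]
Let $\xi\in\overline{B\mathcal H}$ be a unit vector. Apply Lemma \ref{exact} to $b_g=\tilde gh$ and let $h$ run through an approximate unit of $B$. This gives $\|\sum_g\tilde g\xi g^*\|\le|\Omega|-\eta$, so $\langle\Delta\xi,\xi\rangle\ge\eta^2/|\Omega|=2\epsilon_0$ by the Cauchy-Schwarz inequality. On $\X'$ we have $\Delta=|\Omega|$. On $\X$ the formula $\xi\mapsto g\xi g^*$ is a unitary representation of $\Gamma$, and \eqref{gap} applies.

Thus the spectrum of $\Delta$ misses $(0,2\epsilon_0)$, and its kernel consists of the $\Gamma$-central vectors of $\X$. These are the $R$-central vectors. This proves the first assertion and (a).

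Part (b) follows by functional calculus from
\[
q(\Delta_i)=(\Theta\otimes\id)(\Delta_i^0)+|\Omega|\,(1-\Theta(1))\otimes1.
\]
It implies the first statement of (c). If $y$ commutes with $R$, then by (a) the range of $e$ is invariant under $\tilde y$ and $\tilde y^*$, and $\tilde y$ acts there as $\Theta(y)$. This proves the rest of (c).
\end{proof}

\section{Cutdown Approximation}

We now join the cutdowns $\lambda_i$ into a single asymptotic morphism, using the self-similarity of $R$.

\begin{dfn}
Let $A$ be separable and $D$ unital. A homomorphism $\mu:D\to N_A$ is \emph{divisible} if there are an integer $c\ge1$ and homomorphisms $\pi_i:D\to N_A$ with
\[
\pi_0=\mu,\qquad\pi_i\sim c\cdot\pi_{i+1}\quad(i\ge0),
\]
such that the projection $\bigoplus_{i\ge1}8^i\cdot\pi_i(1)\in M(A^s)$ is equivalent to a projection in $N_A$.
\end{dfn}

If $A$ is stable, every $\mu$ is divisible with $c=1$. For non-stable algebras we shall use $c=16$.

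\begin{thm}\label{lifting}
Let $A$ be separable, let $B$ be exact, and let $\Theta:N_A\to Q(B)\otimes\K$ be any homomorphism. If $\mu:D\to N_A$ is divisible, then $\Theta\mu$ has an asymptotic lift.
\end{thm}

To prepare the proof, let $\E_i$ be the Hilbert module of $\pi_i(1)$ and put
\[
\E=\bigoplus_{i\ge1}H_i\otimes\E_i,\qquad\mathcal L=\mathcal L(\E).
\]
The algebras $R$ and $D$ have commuting unital actions on $\E$. By divisibility, $\mathcal L$ is a corner of $N_A$. After a unitary conjugation, $\Theta$ maps $\mathcal L$ into some $M_k(Q(B))$. Replacing $B$ by $M_k(B)$, we are in the setting of Section 3, and we obtain $e_i$ and $\lambda_i$. From now on $\lambda_i$ is regarded as a map on $D$. The range of $\omega_i$ in $\E\otimes H_i$ is a copy of $\E_i$ with its $D$-action. So Lemma \ref{projection}(b) gives
\begin{equation}\label{qlambda}
q\lambda_i\sim\Theta\pi_i.
\end{equation}
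The next lemma says that $e_i$ is centrally equivalent to $c\cdot e_{i+1}$, relative to $D$.

\begin{lem}\label{central}
For large $i$ there are rectangular matrices $w_i$ over $M(B)$ with $w_i^*w_i=e_i$ and $w_iw_i^*=c\cdot e_{i+1}$ such that, for each $d\in D$, the difference
\[
w_i^*\,(c\cdot\lambda_{i+1}(d))\,w_i-\lambda_i(d)
\]
lies in $B\otimes B(H_i)$ and tends to $0$ in norm.
\end{lem}

\begin{proof}
The equivalences $\pi_i\sim c\cdot\pi_{i+1}$ give an isometry
\[
S:\ \E^{\oplus8}=\bigoplus_{i\ge1}H_{i+1}\otimes\E_i\ \cong\ \bigoplus_{i\ge1}H_{i+1}\otimes\E_{i+1}^{\oplus c}\ \subset\ \E^{\oplus c}.
\]
It is a $c\times8$ matrix over $\mathcal L$ whose entries $S_{ab}$ commute with $D$. With $x\in R$ acting diagonally on $\E^{\oplus c}$, we have
\begin{equation}\label{S}
S^*S=1,\qquad SS^*=1-z,\qquad xS=S\delta(x).
\end{equation}

Shifting the index $i$ identifies $\mathcal P$ with $M_8(\mathcal P)$, which acts faithfully on $\mathcal H^{\oplus8}$. It takes $e$ to $e^+=(e_{i+1})_i$. If we write vectors of $\mathcal H^{\oplus8}$ as rows, the right action of $x\in R$ becomes right multiplication by the matrix $\delta(x)$. So Lemma \ref{projection}(a), applied to this representation, shows that the range of $c\cdot e^+$ is
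\[
\mathcal Y=\{\zeta\in M_{c,8}(\X):\ x\zeta=\zeta\delta(x)\text{ for all }x\in R\}.
\]

For $\xi$ in the range of $e$ put $w\xi=8^{-1/2}(S_{ab}\xi)_{a,b}$. This map is isometric because $S^*S=1$. Its range lies in $\mathcal Y$ by \eqref{S}, since the entries of $\delta(x)$ belong to $R$ and so commute with $\xi$.

To see that $w$ is onto, let $\zeta\in\mathcal Y$. Then $S^*\zeta\in M_8(\X)$ commutes with $\delta(R)=M_8(R)$. Hence $S^*\zeta$ is a diagonal matrix with one repeated entry $\xi$, and $\xi$ is $R$-central. Also $z\zeta=\zeta\delta(z)=0$. Therefore $\zeta=SS^*\zeta=8^{1/2}w\xi$.

Let $\widetilde S$ be the column with the $8c$ entries $8^{-1/2}\widetilde{S_{ab}}$, and put
\[
v_i=(c\cdot e_{i+1})(\widetilde S\otimes1_{H_i})\,e_i.
\]
The sequence $(v_i)$ represents $w$. Thus $v_i^*v_i-e_i\to0$ and $v_iv_i^*-c\cdot e_{i+1}\to0$. For large $i$ let $w_i$ be the partial isometry in the polar decomposition of $v_i$. It has the required initial and final projections. The norm assertion holds because $w$ intertwines the actions of $D$.

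Finally, $q(e_i)$, $q(e_{i+1})$ and the $\Theta(S_{ab})$ commute exactly with $\Theta(D)$. So $q(v_i)$, and hence $q(w_i)$, intertwines $q\lambda_i$ and $c\cdot q\lambda_{i+1}$ exactly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
Choose $m$ so that $w_i$ is defined for all $i\ge m$. Put $Y_m=e_m$ and $Y_{i+1}=(c^{i-m}\cdot w_i)Y_i$. Then $Y_i$ is a partial isometry from $e_m$ to $c^{i-m}\cdot e_i$. The maps
\[
\phi_i(d)=Y_i^*\,(c^{i-m}\cdot\lambda_i(d))\,Y_i
\]
all take values in the fixed algebra $M(B)\otimes B(H_m)$. Direct sums do not increase norms, so by Lemma \ref{projection}(c) these maps are asymptotically *-linear and multiplicative. By Lemma \ref{central}, $\|\phi_{i+1}(d)-\phi_i(d)\|\to0$ and $q\phi_i=q\lambda_m$ for all $i$. Linear interpolation therefore gives an asymptotic lift of $q\lambda_m$. The sum of $c^m$ copies of it lifts $c^m\cdot q\lambda_m$, which is equivalent to $\Theta\mu$ by \eqref{qlambda}.
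\end{proof}

\section{K-theory of the Minimal Ideal}

Throughout this section $A$ satisfies the Standing Condition. We first produce divisible homomorphisms, and then use them to compute $K_*(I_A)$.

Call a C*-algebra $E$ \emph{admissible} if it is separable and $\Z$-stable and $\widetilde A\subset E\subset M(A)$. By Theorem \ref{FS}, every countable subset of $M(A)$ lies in an admissible algebra.

\begin{lem}\label{mu}
Let $E$ be admissible. There are an approximately inner endomorphism $\iota$ of $E$ and homomorphisms $\mu_t:E\to N_A$, for $0<t<\infty$, with the following properties.
\begin{enumerate}
\item[(a)] $\mu_s\oplus\mu_t\sim\mu_{s+t}$ and $\iota\oplus\mu_1\sim\mu_1\oplus\mu_1$.
\item[(b)] If $P$ is a nonzero projection in $M_n(E)$, then $\mu_t(P)$ is soft of rank $t\widehat P$.
\item[(c)] $\mu_1$ is divisible.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{TW} there is an isomorphism $\vartheta:E\to E\otimes\Z$ that is approximately unitarily equivalent to $x\mapsto x\otimes1$. It carries the ideal $A$ onto $A\otimes\Z$, so it extends to an isomorphism $M(A^s)\to M(A\otimes\Z^s)$. Choose soft projections $p_t\in M(\Z^s)$ of trace $t$, and put
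\[
\iota(x)=\vartheta^{-1}(x\otimes1_\Z),\qquad\mu_t(x)=\vartheta^{-1}(x\otimes p_t).
\]
Then $\iota$ is approximately inner. Theorem \ref{soft} gives $p_s\oplus p_t\sim p_{s+t}$ and $1_\Z\oplus p_1\sim p_1\oplus p_1$, which proves (a).

The projection $P\otimes p_t$ is soft because $p_t$ is. Every trace on $A\otimes\Z$ is a product with the trace of $\Z$. So the rank of $\mu_t(P)$ is $t$ times the rank of $\iota(P)$, and $\iota(P)\sim P$. This proves (b). Since $t\Sigma_A\in L_0(A)$, we may conjugate each $\mu_t$ so that its range lies in $N_A$.

For (c), take $c=16$ and $\pi_i=\mu_{16^{-i}}$. The projection $\bigoplus_{i\ge1}8^i\cdot\pi_i(1)$ is soft of rank $\sum_{i\ge1}2^{-i}\Sigma_A=\Sigma_A$. So it is equivalent to the unit of $M(A)$.
\end{proof}

Computations like the next one are known; see in particular Lin and Ng \cite{LN}. We include a proof in the generality needed here.

\begin{lem}\label{sixterm}
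Every projection in $I_A$ has rank in $\Aff(A)$. Rank induces an isomorphism $K_0(I_A)\cong\Aff(A)$, and $K_1(I_A)=0$. Hence there is an exact sequence
\[
0\to K_1(J_A)\xrightarrow{\ \partial_A\ }K_0(A)\xrightarrow{\ \rho_A\ }\Aff(A)\to K_0(J_A)\to K_1(A)\to0.
\]
\end{lem}

\begin{proof}
Fix a soft projection $P\in N_A$ with rank in $\Aff(A)$. By Theorem \ref{minimal} it is full in $I_A$, so $I_A$ has the K-theory of $PN_AP=M(PA^sP)$. Each projection $P'\in I_A$ satisfies $P'\oplus P''\sim n\cdot P$ for some $P''$ and $n$. The two ranks on the left are lower semicontinuous with a continuous sum, so they are continuous. Thus rank is defined on $K_0(I_A)$, and on $K_0(A)$ it restricts to $\rho_A$. It is onto by Theorem \ref{soft}. It is injective because two projections of equal rank become soft, and hence equivalent, after $P$ is added to both.

The matrix algebras over $PA^sP$ satisfy the Standing Condition. So it remains to show, for any $A$ satisfying that condition, that each unitary $u\in M(A)$ is trivial in $K_1(N_A)$. Choose an admissible algebra containing $u$, and put $u_n=\mu_{2^{-n}}(u^{2^n})$ for $n\ge0$. By Lemma \ref{mu}(a), $u_n$ is equivalent to $v\oplus v$, where $v=\mu_{2^{-n-1}}(u^{2^n})$ and $v^2=u_{n+1}$. The usual rotation joins $v\oplus v$ to $u_{n+1}\oplus1$, with a Lipschitz constant independent of $n$.

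The direct sum of these paths is a norm continuous path on a module of rank $2\Sigma_A$. Hence
\[
\Big[\bigoplus_{n\ge0}u_n\Big]=\Big[\bigoplus_{n\ge1}u_n\Big]\quad\text{in }K_1(N_A),
\]
and so $[\mu_1(u)]=[u_0]=0$. By Lemma \ref{mu}(a) again, $[u]=[\iota(u)]=[\mu_1(u)]=0$.
\end{proof}

\begin{lem}\label{coronaequiv}
Let $F,F'\in L_0(A)$. Then $q(P_F)\sim q(P_{F'})$ if and only if $F=F'+\rho_A(\alpha)$ for some $\alpha\in K_0(A)$.
\end{lem}

\begin{proof}
Suppose the images are equivalent. After a unitary conjugation we have $P_F-P_{F'}\in A^s$. This pair defines a class $\alpha\in K_0(A)$. Its image in $K_0$ of any ideal containing both projections is $[P_F]-[P_{F'}]$.

Given $\tau\in T(A)$, let $I_\tau$ be the closure of the ideal of definition of $\tau$ in $N_A$. It contains $A^s$, and a projection lies in $I_\tau$ exactly when its trace is finite. So $F(\tau)$ and $F'(\tau)$ are both infinite or both finite. In the finite case, pairing $\tau$ with $K_0(I_\tau)$ gives $F(\tau)-F'(\tau)=\rho_A(\alpha)(\tau)$.

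Conversely, let $F=F'+\rho_A(\alpha)$. Edwards' separation theorem for Choquet simplices gives $f\in\Aff(A)$ with $\max(0,\rho_A(\alpha))<f<F$. Put $f'=f-\rho_A(\alpha)$. Then
\[
P_F\sim P_{F-f}\oplus P_f,\qquad P_{F'}\sim P_{F-f}\oplus P_{f'}.
\]
By Lemma \ref{sixterm}, $q(P_f)$ and $q(P_{f'})$ have the same class in $K_0(J_A)$. They are nonzero and $J_A$ is purely infinite and simple, so they are equivalent.
\end{proof}

\section{K-theory of Corona Isomorphisms}

We prove Theorem \ref{invariant} in the first three subsections, and then deduce Theorems \ref{main} and \ref{rotation}. Let $A$ and $B$ satisfy the Standing Condition and let $\Psi:Q(A)\to Q(B)$ be an isomorphism. We also write $\Psi$ for $\Psi\otimes\id_\K$. Since $J_A$ and $J_B$ are the smallest nonzero ideals, $\Psi(J_A)=J_B$.

For each admissible $E\subset M(A)$, Theorem \ref{lifting} and Lemma \ref{mu}(c) give an asymptotic lift
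\[
\phi:E\to N_B\qquad\text{of}\qquad\sigma=\Psi q\mu_1.
\]
If $P\in M_n(E)$ is a soft projection, then $\mu_1(P)\sim P$ by Lemma \ref{mu}(b). Hence
\begin{equation}\label{liftP}
q(\phi[P])\sim\Psi q(P).
\end{equation}
In particular, $\phi[P]$ is soft.

\subsection{The Traces}
The lift $\phi$ depends on $E$. To remove this dependence from the ranks, we use one generic real number. Let $T_b\subset T(A)$ be the set on which $\Sigma_A$ is finite. Choose $r>0$ such that, for each of the sets $Y=T(A),\,T_b,\,T(B)$ and all $\alpha,\alpha'$ in the corresponding $K_0$-group,
\begin{equation}\label{generic}
r\rho(\alpha)=\rho(\alpha')\text{ on }Y\quad\Longrightarrow\quad\rho(\alpha)=0\text{ on }Y.
\end{equation}
The groups are countable, so this excludes only countably many $r$. For $F\in L_0(A)$ and $G\in L_0(B)$ write $F\leftrightarrow G$ if
\[
\Psi q(P_F)\sim q(P_G)\qquad\text{and}\qquad\Psi q(P_{rF})\sim q(P_{rG}).
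\]

\begin{lem}\label{ranks}
For each $F\in L_0(A)$ there is a countable set $X_F\subset M(A)$ with the following property. If $E$ is admissible and contains $X_F$, then the rank $G$ of $\phi[P_F]$ satisfies $F\leftrightarrow G$.
\end{lem}

\begin{proof}
Let $m,n$ be positive integers. By Theorem \ref{soft}, $m\cdot P_F\precsim n\cdot P_{rF}$ when $m/n<r$, and $n\cdot P_{rF}\precsim m\cdot P_F$ when $m/n>r$. Let $X_F$ consist of the matrix entries of $P_F$, of $P_{rF}$, and of partial isometries implementing all these relations. If $X_F\subset E$, the same relations hold between $\phi[P_F]$ and $\phi[P_{rF}]$. So $\phi[P_{rF}]$ has rank $rG$, and the lemma follows from \eqref{liftP}.
\end{proof}

Let $f\in\Aff^{++}(A)$. By the lemma, $f\leftrightarrow h$ for some $h$. Since $\Psi(J_A)=J_B$, we have $P_h\in I_B$, so $h\in\Aff^{++}(B)$. If also $f\leftrightarrow h'$, then $h-h'$ and $r(h-h')$ both lie in $\rho_B(K_0(B))$ by Lemma \ref{coronaequiv}. Hence $h=h'$ by \eqref{generic}.

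The same argument applies to $\Psi^{-1}$, and the relation $\leftrightarrow$ is additive. It therefore restricts to an additive bijection $\Aff^{++}(A)\to\Aff^{++}(B)$, which extends to a group isomorphism
\[
\gamma:\Aff(A)\to\Aff(B).
\]
As $\gamma$ and $\gamma^{-1}$ preserve strict positivity, they are positive and real linear. The cone $T(A)$ has a compact base, so it is the cone of positive linear functionals on $\Aff(A)$ with the weak* topology. Thus $\gamma f=f\circ\gamma^*$ for a linear homeomorphism $\gamma^*:T(B)\to T(A)$. We use the same formula to define $\gamma$ on $L(A)$.

\subsection{The Scale}
We claim that for each $F\in L_0(A)$ there is $G\ge\gamma F$ with $F\leftrightarrow G$. Write $F=\sup f_n$ with $f_n\in\Aff^{++}(A)$ and $f_n<F$. Then $P_{f_n}\precsim P_F$. Choose an admissible $E$ that contains $X_F$, all the $X_{f_n}$, and the entries of partial isometries implementing these relations. The rank $G$ of $\phi[P_F]$ dominates the rank $\gamma f_n$ of each $\phi[P_{f_n}]$. This proves the claim.

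Apply the claim to $\Sigma_A$, and then apply it for $\Psi^{-1}$ to the resulting $G$. We obtain
\[
\Sigma_A\leftrightarrow G,\qquad F'\leftrightarrow G,\qquad F'\ge\gamma^{-1}G\ge\Sigma_A.
\]
By Lemma \ref{coronaequiv} there are $\beta,\beta'\in K_0(A)$ with
\[
F'=\Sigma_A+\rho_A(\beta),\qquad rF'=r\Sigma_A+\rho_A(\beta').
\]
So $r\rho_A(\beta)=\rho_A(\beta')$ on $T_b$, and \eqref{generic} shows that $F'=\Sigma_A$ on $T_b$. Off $T_b$ both functions are infinite. Hence $F'=\Sigma_A$, which forces $G=\gamma\Sigma_A$.

Since $\Psi$ is unital, $q(P_G)$ is equivalent to the unit of $Q(B)$. Lemma \ref{coronaequiv} now gives $\gamma\Sigma_A=\Sigma_B+\rho_B(\alpha)$ for some $\alpha\in K_0(B)$.

\subsection{The K-Groups}
Consider the diagram with exact rows
\begin{equation}\label{ladder}
\begin{CD}
0@>>>K_1(J_A)@>{\partial_A}>>K_0(A)@>{\rho_A}>>\Aff(A)@>>>K_0(J_A)\\
@.@VV{\Psi_*}V@VV{\kappa_0}V@VV{\gamma}V@VV{\Psi_*}V\\
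0@>>>K_1(J_B)@>{\partial_B}>>K_0(B)@>{\rho_B}>>\Aff(B)@>>>K_0(J_B).
\end{CD}
\end{equation}
The right square commutes by the definition of $\gamma$. Passing to cokernels gives the isomorphism $\kappa_1:K_1(A)\to K_1(B)$. It remains to construct a homomorphism $\kappa_0$ for which the other two squares commute. It will be an isomorphism by the five lemma.

Fix a soft projection $P\in M(A)$ with rank in $\Aff(A)$. For an admissible algebra $E$ containing $P$, let $E_0$ be the ideal of $E$ generated by $P$. It contains $A$, and $I_A$ is the inductive limit of the algebras $E_0\otimes\K$. For each $\beta\in K_0(A)$ write $\rho_A(\beta)=f_\beta-f'_\beta$ with $f_\beta,f'_\beta\in\Aff^{++}(A)$. The groups $K_0(A)$ and $K_1(J_A)$ are countable. So, by Lemma \ref{sixterm} and the continuity of K-theory, we can fix $E$ with the following properties.
\begin{enumerate}
\item[(i)] For each $\beta$, the algebra $E$ contains $X_{f_\beta}$ and $X_{f'_\beta}$, the projections $P_{f_\beta}$ and $P_{f'_\beta}$ are matrices over $E_0$, and the image of $\beta$ in $K_0(E_0)$ is $[P_{f_\beta}]-[P_{f'_\beta}]$.
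\item[(ii)] The map $K_1(E_0/A)\to K_1(J_A)$ is onto.
\end{enumerate}

Put $\nu=\Psi q\iota$. This homomorphism vanishes on $A$. Since $\iota$ is approximately inner, $\nu$ induces the same map as $\Psi$ on $K_*(E_0/A)$. By Lemma \ref{mu}(a) we have $\nu\oplus\sigma\sim\sigma\oplus\sigma$. Hence a unitary conjugate $\phi^+:E\to M_2(N_B)$ of $\phi\oplus\phi$ is an asymptotic lift of $\nu\oplus\sigma$.

As $\iota(P)\sim\mu_1(P)\sim P$, both $\nu$ and $\sigma$ map $E_0$ into $J_B$. So $\psi=(\phi^+,\phi)$ is an asymptotic morphism from $E_0$ to the C*-algebra
\[
\mathcal D=\{(y,y')\in M_2(I_B)\oplus I_B:\ q(y)=j\oplus q(y')\text{ for some }j\in J_B\}.
\]
The map $(y,y')\mapsto j$ gives an extension
\begin{equation}\label{D}
0\to\mathcal D_0\to\mathcal D\to J_B\to0.
\end{equation}
Each $\psi_t$ maps $A$ into $\mathcal D_0$ and induces $\nu$ on the quotients.

The second coordinate $\mathcal D_0\to I_B$ has kernel $M_2(B^s)$ and the splitting $y'\mapsto(0\oplus y',y')$. Thus $K_0(\mathcal D_0)=K_0(B)\oplus K_0(I_B)$. Let $d$ be the projection onto the first summand, and define
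\[
\kappa_0=d\circ(\psi|_A)_*:K_0(A)\to K_0(B).
\]

The map $\rho_Bd$ is the difference of the two maps $K_0(\mathcal D_0)\to K_0(I_B)$ induced by the coordinates, as one checks on each summand. Therefore, by (i) and Lemma \ref{ranks},
\[
\rho_B\kappa_0(\beta)=\phi^+_*(\beta)-\phi_*(\beta)=\phi_*(\beta)=\gamma f_\beta-\gamma f'_\beta=\gamma\rho_A(\beta).
\]
So the middle square of \eqref{ladder} commutes.

The homomorphism $y\mapsto(y\oplus0,0)$ maps the extension $B^s\to I_B\to J_B$ into \eqref{D}, and it is the identity on $J_B$. So the boundary map $\partial$ of \eqref{D} satisfies $d\partial=\partial_B$. Let $x\in K_1(E_0/A)$ have image $x'\in K_1(J_A)$. Naturality of boundary maps (Section \ref{asymptotic}) gives
\[
\kappa_0\partial_A(x')=d\,\partial\,\nu_*(x)=\partial_B\Psi_*(x').
\]
By (ii), the left square commutes. This proves Theorem \ref{invariant}.\qed

\subsection{Proof of Theorem \ref{main}}
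We noted in the Introduction that a rank one cutdown of $B$ has corona $Q(B)$.

Suppose first that $A$ and $B$ both have nonzero traces. By Theorem \ref{invariant}, it is enough to show that $A$ is a rank one cutdown of $B$ whenever the data in that theorem exist. Put $G=\gamma\Sigma_A=\Sigma_B+\rho_B(\alpha)$. Then $G\in L_0(B)$, because $n\Sigma_B-\rho_B(\alpha)\in L(B)$ for large $n$. The algebra $P_GB^sP_G$ is non-unital and classifiable, with scale $G$. So it is isomorphic to $A$ by Theorem \ref{classification}.

By Lemma \ref{coronaequiv}, $q(P_G)$ is equivalent to the unit of $Q(B)$. After a unitary conjugation, $P_G-1_{M(B)}\in B^s$. Then $P_G\in\widetilde B\otimes\K$, and $P_G$ is equivalent there to a projection $p\in M_n(\widetilde B)$ whose scalar part has rank one. Thus $A\cong pM_n(B)p$. If one of the algebras is stable, then by \eqref{data} both scales are infinite on all nonzero traces, and $A\cong B$ by Theorem \ref{classification}.

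Now suppose that $Q(A)\cong Q(B)$ and that one of the algebras, say $A$, has no nonzero trace. Then $A$ is stable, and $Q(A)$ is simple with countable K-groups $K_j(Q(A))\cong K_{1-j}(A)$. If $B$ had a nonzero trace, we would have $J_B=Q(B)\otimes\K$, whose $K_0$-group is uncountable by Lemma \ref{sixterm}. So $B$ is also purely infinite and stable, and $K_*(A)\cong K_*(B)$. Hence $A\cong B$.\qed

\subsection{Proof of Theorem \ref{rotation}}
The algebras $A_\theta$ and $A_\theta^\Phi$ are classifiable, by the structure theorems of \cite{EE} and \cite{BK}, and each has a unique tracial state. For $A_\theta$ the trace is an isomorphism of $K_0$ onto $G_\theta$, and $K_1=\mathbb Z^2$. For $A_\theta^\Phi$ the trace maps $K_0=\mathbb Z^6$ onto $G_\theta$, and $K_1=0$ (see \cite[Section 2.3]{Wa}). Thus $K_0(A_\theta^\Phi)=\mathbb Z^4\oplus G_\theta$, with the trace as second coordinate. In both cases $\gamma$ is multiplication by some $\lambda>0$, and the data in Theorem \ref{invariant} exist exactly when (3) holds. Now apply Theorem \ref{main}.\qed

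\section{Stable Coronas}

Here we prove Theorem \ref{super}. We may assume that $A$ and $B$ are stable. Let $\Psi:Q(A)\to Q(B)$ be an isomorphism. By Theorem \ref{main} it suffices to show that $B$ is classifiable. It is $\Z$-stable by Theorem \ref{FS}, and three properties remain.

\subsection{Simplicity}
Let $I$ be a nonzero ideal of $B$. Choose a projection $P\in M(B)$ whose Hilbert $B$-module is $\ell^2\otimes I$. Then $P\notin B$. The Cuntz algebra $\mathcal O_2$ acts unitally on $\ell^2$, and this gives a homomorphism $\mathcal O_2\to N_B$ with $1\mapsto P$. It is divisible because $B$ is stable.

Apply Theorem \ref{lifting} to $\Psi^{-1}q$, whose target is the corona of the exact algebra $A$. We obtain a projection $P'\in N_A$ with
\[
q(P')=\Psi^{-1}q(P)\neq0,\qquad P'\sim P'\oplus P'.
\]
If $A$ has nonzero traces, they are all infinite on $P'$, so $P'\sim1_{M(A)}$ by Theorem \ref{soft}. Otherwise $Q(A)$ is simple. In both cases $q(P)$ is full in $Q(B)$. But $q(P)$ lies in the kernel of the unital map $Q(B)\to Q(B/I)$. So $Q(B/I)=0$. As $B/I$ is stable, it follows that $I=B$.

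\subsection{Nuclearity}
The algebra $A$ is nuclear and has the corona factorization property \cite{RoZ,OPR}. The absorption theorem of \cite{EK,KN} therefore takes the following form. Let $C$ be separable and unital, and let $\sigma:C\to Q(A)$ be a unital homomorphism taking nonzero elements to full elements. Then $\sigma\oplus q\pi'\sim\sigma$ for every unital homomorphism $\pi':C\to M(A)$.

Let $C$ be the full C*-algebra of the free group on countably many generators. Choose a unital surjection $\pi:C\to\widetilde B$, and a faithful unital representation $m:C\to B(\ell^2)$ of infinite multiplicity. Identify $Q(B)$ with $Q(B\otimes\K)$. The absorption theorem applies to $\sigma=\Psi^{-1}q(1\otimes m)$.

The homomorphism $\Psi^{-1}q(\pi\otimes1)$ has a unital completely positive lift \cite[Theorem 13.1.3]{BO}. By Kasparov's Stinespring theorem it is a compression of some $q\pi'$, and hence of $\sigma$. Applying $\Psi$, we find a contraction $w\in M(B\otimes\K)$ with
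\[
\pi(x)\otimes1-w^*(1\otimes m(x))w\ \in\ B\otimes\K\qquad(x\in C).
\]
For $b\in B$ put $y_n=w(b\otimes e_{n1})$, where the $e_{jk}$ are matrix units of $\K$. Then
\[
b^*\pi(x)b\otimes e_{11}=\lim_ny_n^*(1\otimes m(x))y_n.
\]
Each map on the right is nuclear: since $y_n\in B\otimes\K$, it is a limit of maps factoring through finite-dimensional compressions of $m$. Letting $b$ run through an approximate unit, we see that $\pi:C\to B^{**}$ is weakly nuclear.

Represent $W=B^{**}$ normally and faithfully on a Hilbert space $H$. By \cite[Theorem 3.8.5]{BO}, the product of $\pi$ and the inclusion of $W'$ is continuous on the minimal tensor product $C\otimes W'$. Extend it to a unital completely positive map on $C\otimes B(H)$. Its restriction to $1\otimes B(H)$ is a conditional expectation onto $\pi(C)'=W'$. So $W'$ is injective, hence so is $B^{**}$, and $B$ is nuclear \cite[Section 9.3]{BO}.

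\subsection{The UCT}
For separable nuclear $D$, the group $KK^1(D,A)$ consists of the homomorphisms $D\to Q(A)$, modulo unitary equivalence and addition of those that lift to homomorphisms \cite{Bl}. Composition with $\Psi$ respects sums and unitary equivalence in the corona.

If $\sigma:D\to Q(A)$ lifts, then $\sigma\oplus\sigma'$ is equivalent to $\sigma'$, where $\sigma'$ is the image of the infinite repeat of the lift. The same relation holds after applying $\Psi$, so $\Psi\sigma$ is zero in the group $KK^1(D,B)$. Using $\Psi^{-1}$ as well, we obtain isomorphisms
\[
KK^1(D,A)\cong KK^1(D,B)
\]
that are natural for homomorphisms between separable nuclear algebras $D$.

They are also natural for KK-classes. A class in $KK(D,D')$ is given by an extension $0\to D'\otimes\K\to D''\to D\to0$ with two splittings $s_\pm$, and $D''$ is nuclear. The class acts on an element of $KK^1(D'\otimes\K,\,\cdot\,)$ by taking its unique extension to $D''$ that is killed by $s_-^*$, and then applying $s_+^*$. This description involves only homomorphisms.

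Since $A$ and $B$ are both nuclear, Yoneda's lemma shows that their suspensions are KK-equivalent. So $B$ satisfies the UCT, and Theorem \ref{super} is proved.\qed

\section{Appendix: Construction of the Kazhdan Group}

We prove Lemma \ref{group}. Elementary matrices over a finitely generated ring with large matrix quotients were used by Kassabov \cite{Ka} to build expanders. We adjoin finite Heisenberg groups to such a group, and choose the ring so that the result is self-similar. Two theorems about a finitely generated unital ring $\Lambda$ are needed. The group $\mathrm{EL}_3(\Lambda)$ has property (T) \cite{EJ}, and the pair $(\mathrm{EL}_2(\Lambda)\ltimes\Lambda^2,\Lambda^2)$ has relative property (T) \cite{Ka}.

Let $V_i$ be the $\mathbb F_2$-vector space with basis $b_1,\dots,b_i$. Let $s_i$ be the truncated shift $b_k\mapsto b_{k+1}$, $b_i\mapsto0$, and let $t_i$ be its transpose. Let $\Lambda\subset\prod_i\operatorname{End}(V_i)$ be the unital ring generated by $s=(s_i)$ and $t=(t_i)$. It is closed under transposition. Identify $H_i$ with $\ell^2(V_i^3)$, so that the $k$-th tensor factor $\mathbb C^8$ records the three coefficients of $b_k$.

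The group $G=\mathrm{EL}_3(\Lambda)$ acts on each $V_i^3$, and so on each $H_i$ by permutation unitaries. Regard $b_1$ as a constant sequence and put $W=(\Lambda b_1)^3\subset\prod_iV_i^3$. For $w\in W$ define unitaries on each $H_i$ by
\[
(X(w)\xi)(v)=\xi(v+w_i),\qquad(Z(w)\xi)(v)=(-1)^{w_i\cdot v}\,\xi(v).
\]
Let $\Gamma$ be the group generated by $G$, $X(W)$ and $Z(W)$. Since $W$ maps onto $V_i^3$, the operators $X(w)$ and $Z(w)$ already generate $B(H_i)$.

\subsection{Property (T)}
For $g\in G$ we have
\[
gX(w)g^{-1}=X(gw),\qquad gZ(w)g^{-1}=Z((g^T)^{-1}w),
\]
and $g\mapsto(g^T)^{-1}$ is an automorphism of $G$. Hence $\Gamma$ is generated by finitely many involutions: the elementary matrices $E_{jk}(a)$ with $a\in\{1,s,t\}$, and the $X(w)$, $Z(w)$ with $w\in(\mathbb F_2b_1)^3$. In particular, the abelianization of $\Gamma$ is finite.

The commutator of $X(w)$ and $Z(w')$ is a sequence of signs, so these commutators generate a central subgroup $\Gamma_0$. Every element of $\Gamma/\Gamma_0$ has the form $X(w)Z(w')g$. So, as a set, $\Gamma/\Gamma_0$ is the product of five subgroups: four images of $\Lambda^2$ and the image of $G$. By the two theorems quoted, each of these has relative property (T) in $\Gamma/\Gamma_0$.

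A sufficiently invariant unit vector is therefore moved by at most $1/10$ by each of the five subgroups, and so by at most $1/2$ by the whole group. The closed convex hull of its orbit then contains a nonzero fixed vector. Thus $\Gamma/\Gamma_0$ has property (T). A central extension of such a group has property (T) if its abelianization is finite \cite[Theorem 1.7.11]{BHV}. So $\Gamma$ has property (T).

\subsection{Self-Similarity}
We work on the spaces $H_{i+1}=\mathbb C^8\otimes H_i$, $i\ge1$. Let $M^{(1)}$ and $M^{(2)}$ be the copies of $M_8(\mathbb C)$ acting on the first and second tensor factors. They are generated by the $X(w)$ and $Z(w)$ with $w$ in $(\mathbb F_2b_1)^3$ and in $(\mathbb F_2sb_1)^3$, respectively. So both lie in $\delta(R)$.

The element $p=1-st\in\Lambda$ is the coordinate projection onto $b_1$. Put
\[
1'=1-p,\qquad s'=s-sp,\qquad t'=t-pt.
\]
On $V_{i+1}=\mathbb F_2b_1\oplus V_i$ these act as $0\oplus1$, $0\oplus s_i$ and $0\oplus t_i$. With $a$ ranging over $\{1,s,t\}$, the generators found above give
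\[
\delta(R)=C^*\big(M^{(1)},\,E_{jk}(a)\big),\qquad M_8(R)=C^*\big(M^{(1)},\,M^{(2)},\,E_{jk}(a')\big).
\]
Since $a'\in\Lambda$, we get $M_8(R)\subset\delta(R)$. Conversely, $E_{jk}(a)=E_{jk}(a')E_{jk}(a-a')$. The operator $a-a'$ involves only $b_1$ and $b_2$, so $E_{jk}(a-a')\in M^{(1)}\otimes M^{(2)}$. Hence $\delta(R)\subset M_8(R)$, and Lemma \ref{group} is proved.\qed

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.

\bibitem{Bl} B. Blackadar, \emph{K-Theory for Operator Algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{BK} O. Bratteli, A. Kishimoto, \emph{Non-commutative spheres III: Irrational rotations}, Comm. Math. Phys. {\bf147} (1992), 605--624.

\bibitem{BO} N. P. Brown, N. Ozawa, \emph{C*-Algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, \emph{Classifying *-homomorphisms I: Unital simple nuclear C*-algebras}, arXiv:2307.06480.

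\bibitem{CF} S. Coskey, I. Farah, \emph{Automorphisms of corona algebras, and group cohomology}, Trans. Amer. Math. Soc. {\bf366} (2014).

\bibitem{CEI} K. Coward, G. A. Elliott, C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C*-algebras}, J. Reine Angew. Math. {\bf623} (2008), 161--193.

\bibitem{El} G. A. Elliott, \emph{Derivations of matroid C*-algebras II}, Ann. of Math. {\bf100} (1974), 407--422.

\bibitem{EE} G. A. Elliott, D. E. Evans, \emph{The structure of the irrational rotation C*-algebra}, Ann. of Math. {\bf138} (1993), 477--501.

\bibitem{EK} G. A. Elliott, D. Kucerovsky, \emph{An abstract Voiculescu-Brown-Douglas-Fillmore absorption theorem}, Pacific J. Math. {\bf198} (2001), 385--409.

\bibitem{ERS} G. A. Elliott, L. Robert, L. Santiago, \emph{The cone of lower semicontinuous traces on a C*-algebra}, Amer. J. Math. {\bf133} (2011), 969--1005.

\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. {\bf179} (2010), 303--347.

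\bibitem{Fa} I. Farah, \emph{Calkin algebra, Kazhdan's property (T), strongly self-absorbing C*-algebras}, arXiv:2208.12301.

\bibitem{FGVV} I. Farah, S. Ghasemi, A. Vaccaro, A. Vignati, \emph{Corona rigidity}, arXiv:2201.11618.

\bibitem{FS} I. Farah, G. Szab\'o, \emph{Coronas and strongly self-absorbing C*-algebras}, arXiv:2411.02274.

\bibitem{FLL} X. Fu, K. Li, H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. {\bf106} (2022).

\bibitem{GL} G. Gong, H. Lin, \emph{On classification of non-unital amenable simple C*-algebras, III, Stably projectionless C*-algebras}, arXiv:2112.14003.

\bibitem{KNZ} V. Kaftal, P. W. Ng, S. Zhang, \emph{The minimal ideal in multiplier algebras}, J. Operator Theory {\bf79} (2018).

\bibitem{Ka} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. {\bf170} (2007), 297--326.

\bibitem{Ki} A. Kishimoto, \emph{Central sequence algebras of a purely infinite simple C*-algebra}, Canad. J. Math. {\bf56} (2004), 1237--1258.

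\bibitem{KN} D. Kucerovsky, P. W. Ng, \emph{The corona factorization property and approximate unitary equivalence}, Houston J. Math. {\bf32} (2006), 531--550.

\bibitem{Li} H. Lin, \emph{Simple C*-algebras with continuous scales and simple corona algebras}, Proc. Amer. Math. Soc. {\bf112} (1991), 871--880.

\bibitem{LN} H. Lin, P. W. Ng, \emph{The corona algebra of the stabilized Jiang-Su algebra}, J. Funct. Anal. {\bf270} (2016); \emph{Extensions of C*-algebras by a small ideal}, Int. Math. Res. Not. (2023).

\bibitem{MT} V. Manuilov, K. Thomsen, \emph{On the lack of inverses to C*-extensions related to property T groups}, Canad. Math. Bull. {\bf50} (2007), 268--283.

\bibitem{MV} P. McKenney, A. Vignati, \emph{Forcing axioms and coronas of C*-algebras}, arXiv:1806.09676.

\bibitem{OPR} E. Ortega, F. Perera, M. R\o rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a C*-algebra}, Int. Math. Res. Not. (2012), 34--66.

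\bibitem{PW} N. C. Phillips, N. Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. {\bf139} (2007), 185--202.

\bibitem{Pi} G. Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. {\bf16} (2014), 1183--1219.

\bibitem{RoI} M. R\o rdam, \emph{Ideals in the multiplier algebra of a stable C*-algebra}, J. Operator Theory {\bf25} (1991), 283--298.

\bibitem{RoZ} M. R\o rdam, \emph{The stable and the real rank of $\Z$-absorbing C*-algebras}, Internat. J. Math. {\bf15} (2004), 1065--1084.

\bibitem{RoBook} M. R\o rdam, E. St\o rmer, \emph{Classification of Nuclear C*-Algebras. Entropy in Operator Algebras}, Springer, 2002.

\bibitem{TW} A. S. Toms, W. Winter, \emph{Strongly self-absorbing C*-algebras}, Trans. Amer. Math. Soc. {\bf359} (2007), 3999--4029.

\bibitem{Vi} A. Vignati, \emph{Rigidity conjectures for continuous quotients}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf55} (2022).

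\bibitem{Wa} S. G. Walters, \emph{K-theory of approximately central projections in the Flip orbifold}, arXiv:2101.01345.

\bibitem{Was} S. Wassermann, \emph{C*-algebras associated with groups with Kazhdan's property T}, Ann. of Math. {\bf134} (1991), 423--431.

\end{thebibliography}
\end{document}
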